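\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D(S)}
\newcommand{\QF}{\mathcal{QF}(S)}
\newcommand{\T}{\mathcal T(S)}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\psl}{\mathrm{PSL}_2(\mathbb C)}
\newcommand{\sm}{\setminus}

\title{Exotic limits of Kleinian surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a closed surface of any genus $g\ge2$, we give a necessary and sufficient
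condition for a Kleinian surface group to be the limit of an exotically
convergent sequence of quasi-Fuchsian groups. The condition is that two
complex twists of the group along one parabolic curve, with parameters $t$ and
$2t$, are discrete and faithful and have that cusp on opposite sides.
We use it to find all the terminal regular b-groups at which quasi-Fuchsian
space self-bumps. They turn out to be exactly the terminal regular b-groups
that are limits of fiber groups of closed hyperbolic $3$-manifolds.
We also compute the Hausdorff limit of a Bers slice under iterated Dehn
twisting.
\end{abstract}

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge 2$, and let $\D$ be the
space of conjugacy classes of discrete faithful representations
$\rho:\pi_1(S)\to\psl$. Its interior $\QF$ consists of the quasi-Fuchsian
groups $Q(X,Y)$, with lower and upper conformal boundaries $X,Y\in\T$.
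Anderson and Canary \cite{AC} discovered that a sequence such as
$Q(\tau^nX,\tau^{2n}Y)$, where $\tau$ is a Dehn twist, converges although both
of its ends twist off to infinity. McMullen \cite{Mc} deduced that $\D$
self-bumps; see also \cite{BH}.

There are two basic questions about this phenomenon: which sequences converge
in this way, and which groups are their limits. Ito \cite{It} answered both for
the once-punctured torus. For general surfaces the first was answered by Brock,
Bromberg, Canary and Lecuire \cite{BBCL}; see also Ohshika \cite{Oh2}.
For the second, there are constructions \cite{AC,Mc,BH} and necessary
conditions. Evans and Holt \cite{EH} found a condition on the conformal
boundary that rules out such convergence, and Ohshika \cite{Oh2} showed that a
limiting b-group must have a cusp that touches no degenerate end.
In this paper we answer the second question in every genus, with no hypothesis
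on the limit group.

We call a convergent sequence $Q(X_n,Y_n)$ \emph{exotic about} a simple closed
curve $\alpha$ if the twisting numbers of $X_n$ and $Y_n$ about $\alpha$ both
tend to infinity in absolute value. Its limit is an \emph{exotic limit}.
If the limit has a closed lower conformal boundary, then up to subsequences a
sequence is exotic about some curve exactly when $X_n$ diverges
(Lemma~\ref{bounded}).

Suppose that $\rho(\alpha)$ is parabolic, and normalize it to be
$z\mapsto z+1$. Regluing the two sides of $\alpha$ by $z\mapsto z+t$ gives a
representation $\rho^t$ for each $t\in\C$, the \emph{complex twist} of $\rho$.
Whenever $\rho^t$ is discrete and faithful, $\alpha$ is either an upper or a
lower cusp of its quotient manifold.

\begin{thm}\label{main}
A point $[\rho]\in\D$ is the limit of a sequence that is exotic about $\alpha$
if and only if $\rho(\alpha)$ is parabolic and there is $t\in\C$ such that
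\begin{enumerate}
\item $\rho^t$ and $\rho^{2t}$ are both discrete and faithful, and
\item $\alpha$ is an upper cusp of one of them and a lower cusp of the other.
\end{enumerate}
In this situation $\alpha$ lies on the same side for $\rho$ as for $\rho^t$.
\end{thm}

Thus, if $M^+$ and $M^-$ are the sets of $t$ for which $[\rho^t]\in\D$ has
$\alpha$ as an upper or a lower cusp, then the exotic limits about $\alpha$
in the plane $\{\rho^t\}$ form the set
\[
(2M^+-M^-)\cup(2M^--M^+).
\]
For the punctured torus this is Ito's formula \cite[Theorem 7.2]{It}.

Every exotic limit is a self-bumping point, and the converse holds at the
quasiconformally rigid points of a Bers boundary (Theorem~\ref{bump}).
The most explicit case is that of a \emph{terminal regular b-group}.
This is a geometrically finite group whose lower conformal boundary is a closed
surface and whose upper cusps form a pants decomposition
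$\{\alpha_1,\dots,\alpha_d\}$, $d=3g-3$. For a fixed pants decomposition these
groups $\rho_z$ are parametrized by the interior of a Maskit slice
$\M^+\subset\C^d$. The $j$-th coordinate also parametrizes two classical
one-dimensional Maskit slices $\M_j^\pm\subset\C$ (see Section~\ref{sec:maskit}).
A \emph{fiber group} is the fiber subgroup of a closed hyperbolic $3$-manifold
that fibers over the circle with fiber $S$.

\begin{thm}\label{maskit}
For a terminal regular b-group $\rho_z$, the following are equivalent.
\begin{enumerate}
\item $\D$ self-bumps at $[\rho_z]$.
\item $[\rho_z]$ is an exotic limit.
\item $[\rho_z]$ is a limit of fiber groups.
\item For some $j$ there is $\mu\in\M^+$, differing from $z$ only in the $j$-th
coordinate, such that $2\mu_j-z_j\in\M_j^-$.
\end{enumerate}
These conditions hold whenever all the $\im z_j$ are large enough.
\end{thm}

The limit set of a fiber group is the whole sphere, while $\rho_z$ is
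geometrically finite and has an invariant component. Nevertheless, in every
genus the fiber groups accumulate on a nonempty open subset of each Maskit
slice. We also extend Ito's computation of Hausdorff limits of Bers slices
under Dehn twisting to every genus (Theorem~\ref{hausdorff}).

\begin{rem}
We do not determine the whole self-bumping locus. Away from the rigid points of
Bers boundaries, we do not decide whether $\D$ can self-bump at a point that is
not an exotic limit.
\end{rem}

Here is an outline of the proof of Theorem~\ref{main}.
Re-marking an exotic sequence by Dehn twists, as in \cite{KT,It}, produces an
arithmetic progression $\rho^{j\omega}$, $j\in\Z$, of discrete faithful
representations. The results of \cite{BBCL} locate the place where the cusp
changes sides, and this gives $t$.

For the converse we glue $\rho^t$ and $\rho^{2t}$ along their common
restriction to $S\sm\alpha$, and perform Dehn filling on the resulting
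rank-two cusp. For the punctured torus the gluing surface is a totally geodesic
thrice-punctured sphere, a fact used in \cite{Brom,It}. In higher genus it may
have accidental parabolics and degenerate ends, so its limit set need not be a
Jordan curve. We therefore use a version of Klein--Maskit combination in which
the two sides of the surface are complementary only up to measure zero.

Section 2 collects the background, and Section 3 treats complex twists.
The gluing theorem is proved in Section 4 and Theorem~\ref{main} in Section 5.
Sections 6, 7 and 8 deal with Bers slices, self-bumping and
Theorem~\ref{maskit}.

\section{Preliminaries}

\subsection{Kleinian surface groups}

For $[\rho]\in\D$, the quotient manifold $N_\rho$ is homeomorphic to
$S\times\R$ by an orientation-preserving map that induces $\rho$ \cite{Bo}.
Its cusps are represented by two multicurves with no common component, the
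\emph{upper} and the \emph{lower cusps}. After cusp neighborhoods are removed,
the upper ends correspond to the components of the complement of the upper
cusps in $S$, and likewise for the lower ends.

Each end either faces a component of the conformal boundary, or is degenerate
and has an ending lamination that fills its subsurface. No lamination belongs
to both an upper and a lower end. The region of discontinuity splits into an
upper part $\Omega^+$ and a lower part $\Omega^-$. All of this applies also to
the restriction of $\rho$ to an essential subsurface with parabolic boundary.

We use the following results.

\begin{description}
\item[Measure \cite{Bo,Ca1}.] If the region of discontinuity of such a group is
nonempty, then it has full measure in $\hat\C$.

\item[Covering \cite{Ca2}.] Let $N'\to N$ be a covering of hyperbolic
$3$-manifolds with finitely generated fundamental groups, where $N$ has
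infinite volume. Then each degenerate end of $N'$ covers a degenerate end of
$N$ finite-to-one.

\item[Density \cite{BB,BCM,NS,Oh1}.] Every point of $\D$ is a strong limit of
quasi-Fuchsian groups. If its upper conformal boundary is $Y\in\T$, then it
lies in the closed Bers slice
\[
\B_Y=\overline{\{Q(X,Y)\mid X\in\T\}}.
\]
Among the discrete faithful representations for which a given multicurve is
parabolic, the geometrically finite ones with no other cusps are dense.

\item[Filling \cite{FPS}.] Let $N$ be a hyperbolic $3$-manifold with finitely
generated fundamental group. Fill some of its rank-two cusps along slopes whose
normalized lengths tend to infinity. Then the filled manifolds are eventually
hyperbolic, with the same end invariants as $N$. The inclusions are bilipschitz
on an exhaustion of $N$ with constants tending to $1$. Hence the holonomies,
regarded as representations of $\pi_1(N)$, converge to that of $N$.
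\end{description}

The slice $\B_Y$ is compact, and all its points have upper conformal boundary
$Y$. A quasiconformal deformation with dilatation close to $1$ moves the points
of a compact subset of $\D$ uniformly little. It follows that
\begin{equation}\label{conf}
\begin{gathered}
\text{if $Q(X_n,Y_n)\to[\rho]$ and $X_n\to X$ in $\T$,}\\
\text{then $\rho$ has lower conformal boundary $X$.}
\end{gathered}
\end{equation}

\subsection{End invariants of convergent sequences}

Fix a complete marking $\mu_0$ on $S$. Let $\alpha$ be a simple closed curve
and $\tau$ the Dehn twist about it. For $X\in\T$, let $\tw_\alpha(X)\in\Z$ be
the signed twisting about $\alpha$, relative to $\mu_0$, of a shortest curve in
$X$ that crosses $\alpha$. We choose the sign so that
\[
\tw_\alpha(\tau^kX)=\tw_\alpha(X)+k+O(1).
\]
Each $X$ has a neighborhood on which $\tw_\alpha$ varies by at most a universal
constant. Put
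\[
n_\alpha(X)=\max\Big\{\frac1{l_X(\alpha)},\ \sup_W d_W(X,\mu_0)\Big\},
\qquad
m_\alpha(X)=\max\{|\tw_\alpha(X)|,\ n_\alpha(X)\}.
\]
Here $d_W$ is the subsurface projection distance, and $W$ runs over the
non-annular subsurfaces with $\alpha\subset\partial W$. Powers of $\tau$ change
$n_\alpha$ by a bounded amount.

\begin{defn}
A convergent sequence $Q(X_n,Y_n)$ is \emph{exotic about $\alpha$} if
$|\tw_\alpha(X_n)|\to\infty$ and $|\tw_\alpha(Y_n)|\to\infty$.
\end{defn}

The next statement is contained in Theorems 1.1 and 1.2 of \cite{BBCL}.

\begin{thm}[Brock--Bromberg--Canary--Lecuire]\label{BBCL}
Suppose that $Q(X_n,Y_n)\to[\rho]$. After passing to a subsequence, the
following hold for every simple closed curve $\alpha$.
\begin{enumerate}
\item Either one of the sequences $m_\alpha(X_n)$, $m_\alpha(Y_n)$ is bounded,
or both $n_\alpha(X_n)$ and $n_\alpha(Y_n)$ are bounded and
\[
\tw_\alpha(X_n)=ps_n+O(1),\qquad \tw_\alpha(Y_n)=(p+1)s_n+O(1)
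\]
for an integer $p$ and integers $s_n$ with $|s_n|\to\infty$.
\item If $m_\alpha(Y_n)-m_\alpha(X_n)$ tends to $+\infty$ (resp.\ $-\infty$),
then $\alpha$ is an upper (resp.\ lower) cusp of $\rho$.
\item If the projections of $X_n$ to the curve complex of $S$ converge to a
filling lamination, then this is the lower ending lamination of $\rho$.
\end{enumerate}
\end{thm}

We also need the higher genus form of Minsky's Pivot Theorem. It is the Length
Bound Theorem of \cite{BCM}, combined with the estimates for meridian
coefficients in \cite[Section 9]{Mi}.

\begin{thm}[Minsky, Brock--Canary--Minsky]\label{pivot}
Given $B$, there are $\epsilon,C>0$ with the following property. Suppose that
$n_\alpha(X),n_\alpha(Y)\le B$, and that the complex length $\lambda$ of
$\alpha$ in $Q(X,Y)$ has real part less than $\epsilon$. Then
\[
\Big|\frac{2\pi i}{\lambda}\pm\big(\tw_\alpha(Y)-\tw_\alpha(X)\big)\Big|\le C,
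\]
where the sign depends only on orientation conventions.
\end{thm}

\section{Complex twists and limits of cyclic groups}

A parabolic $P\in\psl$ lies in a unique complex one-parameter group $P^t$ with
$P^1=P$. Let $a=\alpha_1\cup\dots\cup\alpha_k$ be a multicurve. Its lifts cut
the universal cover of $S$ into \emph{regions}; fix one of them, $F_0$.

For $h\in\pi_1(S)$, list in order the lifts that separate $F_0$ from $hF_0$.
Let $c_1,\dots,c_r$ be the generators of their stabilizers that translate to
the left as one crosses them, and suppose that the $j$-th lift covers
$\alpha_{i(j)}$. If every $\rho(\alpha_i)$ is parabolic and $t\in\C^k$, put
\begin{equation}\label{twist}
\rho^t(h)=\rho(c_1)^{t_{i(1)}}\cdots\rho(c_r)^{t_{i(r)}}\rho(h).
\end{equation}
This is the usual bending formula. It defines a representation, and
$(\rho^s)^t=\rho^{s+t}$. On the stabilizer of each region, $\rho^t$ is
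conjugate to $\rho$. When $a$ is a single curve $\alpha$, we represent
$\alpha$ by an element that stabilizes a boundary line of $F_0$, so that
$\rho^t(\alpha)=\rho(\alpha)$.

For $t\in\Z^k$, formula \eqref{twist} makes sense for every $\rho$ and gives
the action of a product $\tau^t$ of Dehn twists. We choose the direction of the
Dehn twists so that $\tau^t\cdot\rho=\rho^t$. Recall that
$\tau^t\cdot Q(X,Y)=Q(\tau^tX,\tau^tY)$.

The following lemma is the re-marking device of \cite{KT} and \cite{It}.

\begin{lem}\label{remark}
Let $\rho_n\to\rho$ be discrete faithful representations.
\begin{enumerate}
\item Suppose that each $\rho(\alpha_i)$ is parabolic, and that $k_n\in\Z^k$
satisfy $\rho_n(\alpha_i)^{k_{n,i}}\to\rho(\alpha_i)^{t_i}$. Then
$\tau^{k_n}\cdot\rho_n\to\rho^t$. In particular $[\rho^t]\in\D$.
\item Suppose that $a=\alpha$, that $|k_n|\to\infty$, and that
$\tau^{k_n}\cdot[\rho_n]$ converges. Then $\rho(\alpha)$ is parabolic and
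$\rho_n(\alpha)^{k_n}\to\rho(\alpha)^t$ for some $t\in\C$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{twist}, since $\D$ is closed.

For (2), note that $\rho_n$ and $\tau^{k_n}\cdot\rho_n$ agree on the stabilizer
of $F_0$, whose limiting image is non-elementary. So $\tau^{k_n}\cdot\rho_n$
converges without conjugation. On the stabilizer of the adjacent region, the two
convergent sequences differ by conjugation by $\rho_n(\alpha)^{\pm k_n}$.
Hence these elements converge. This is impossible if $\rho(\alpha)$ is
loxodromic. Finally, the limit commutes with $\rho(\alpha)$.
\end{proof}

In the next two lemmas $[\rho_n]=Q(X_n,Y_n)$ and $\rho_n\to\rho$. We write
$x_n=\tw_\alpha(X_n)$ and $y_n=\tw_\alpha(Y_n)$.

\begin{lem}\label{prog}
Suppose that $\rho(\alpha)$ is parabolic, that $|k_n|\to\infty$, and that
$\rho_n(\alpha)^{k_n}\to\rho(\alpha)^t$. After passing to a subsequence, there
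are integers $p$, $q\ne0$ and $s_n$, with $|s_n|\to\infty$, such that
\[
(x_n,\,y_n,\,k_n)=(p,\,p+1,\,q)\,s_n+O(1).
\]
For every $j\in\Z$ we have $[\rho^{jt}]\in\D$, and $\alpha$ is an upper cusp of
$\rho^{jt}$ if and only if $p+jq\ge0$.
\end{lem}

\begin{proof}
By Lemma~\ref{remark}, $\tau^{jk_n}\cdot\rho_n\to\rho^{jt}$. The twisting
numbers of this sequence are $x_n+jk_n$ and $y_n+jk_n$, up to bounded error.
Pass to a subsequence so that, for $j=0,1,2$, Theorem~\ref{BBCL} applies and
each twisting number is either bounded or tends to infinity in absolute value.

Since $|k_n|\to\infty$, the sequence $x_n+jk_n$ is bounded for at most one $j$,
and so is $y_n+jk_n$. Thus for some $j\in\{0,1,2\}$ both are unbounded.
By Theorem~\ref{BBCL}(1), $n_\alpha(X_n)$ and $n_\alpha(Y_n)$ are bounded, and
$s_n:=y_n-x_n$ satisfies $|s_n|\to\infty$.

Now let $j=0$ or $1$. In either alternative of Theorem~\ref{BBCL}(1) we have
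$x_n+jk_n=p_js_n+O(1)$ for an integer $p_j$; in the first alternative $p_j$ is
$0$ or $-1$. Put $p=p_0$ and $q=p_1-p_0$. Then $q\neq0$ because
$|k_n|\to\infty$.

Finally, for any $j$,
\[
m_\alpha(\tau^{jk_n}Y_n)-m_\alpha(\tau^{jk_n}X_n)
=\big(|p+jq+1|-|p+jq|\big)\,|s_n|+O(1),
\]
and Theorem~\ref{BBCL}(2) determines the side of the cusp.
\end{proof}

\begin{lem}\label{powers}
Suppose that the sequence is exotic about $\alpha$, and let $\lambda_n$ be the
complex length of $\rho_n(\alpha)$. Then $\rho(\alpha)$ is parabolic.
After passing to a subsequence, there are an integer $p\ne0,-1$, integers $s_n$
with $|s_n|\to\infty$, and $\omega\in\C$ such that
\[
(x_n,y_n)=(p,p+1)s_n+O(1),\qquad
\frac{2\pi i}{\lambda_n}=\pm s_n+O(1),\qquad
\rho_n(\alpha)^{s_n}\to\rho(\alpha)^\omega .
\]
\end{lem}

\begin{proof}
The second alternative of Theorem~\ref{BBCL}(1) must hold, with $p\ne0,-1$.
By part (2) of that theorem $\rho(\alpha)$ is parabolic. Theorem~\ref{pivot}
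then gives the estimate for $\lambda_n$.

Write $\rho_n(\alpha)=\exp L_n$, where $L_n$ converges to the nilpotent
logarithm of $\rho(\alpha)$. In $\psl$ we have
$\exp((2\pi i/\lambda_n)L_n)=1$. Hence $\rho_n(\alpha)^{s_n}=\exp(u_nL_n)$,
where $u_n=s_n\mp2\pi i/\lambda_n$ is bounded. Take a subsequence along which
$u_n\to\omega$.
\end{proof}

\section{Gluing along the complement of a multicurve}

Our aim in this section is to combine two groups that differ by a complex twist
and have the twisting curves on opposite sides.

\subsection{Two lemmas}

Suppose that all components of $a$ are cusps of $[\rho]\in\D$. For a component
$W$ of $S\sm a$, let $N_W$ be the corresponding cover of $N_\rho$. For a region
$F$, let $\Omega^\pm(F)$ be the upper and lower parts of the region of
discontinuity of $\rho(\mathrm{Stab}\,F)$.

\begin{lem}\label{disjoint}
Suppose that all components of $a$ are upper cusps of $\rho$. Then the upper
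ends of $N_W$ are the lifts of the upper ends of $N_\rho$ whose subsurfaces lie
in $W$. The sets $\Omega^+(F)$ are unions of components of $\Omega^+(\rho)$,
and they are pairwise disjoint. The same holds with ``lower'' in place of
``upper''.
\end{lem}

\begin{proof}
The subsurface $Z$ of an upper end lies in some $W$. A product neighborhood of
this end lifts isometrically to a neighborhood of an upper end of $N_W$.
These subsurfaces make up all of $W$, apart from cusp curves, so every upper end
of $N_W$ arises in this way.

The components of $\Omega^+(\rho)$ correspond bijectively to the lifts of those
$Z$ whose ends are geometrically finite. The set $\Omega^+(F)$ is the union of
the components whose lifts lie in $F$.
\end{proof}

In the next lemma, $|\cdot|$ is spherical measure, and relations between sets
are understood up to measure zero.

\begin{lem}\label{pingpong}
Let a group $G$ act on a tree whose vertices all have valence at least three,
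and let $\hat\rho:G\to\psl$ be a representation. Suppose that each oriented
edge $e$ is assigned a measurable set $D(e)\subset\hat\C$ such that
\begin{enumerate}
\item $D(he)=\hat\rho(h)D(e)$ for all $h\in G$;
\item $|D(e)|>0$ and $D(\bar e)=\hat\C\sm D(e)$;
\item distinct edges with the same initial vertex have disjoint sets.
\end{enumerate}
If $\hat\rho$ is discrete and faithful on the stabilizer of one oriented edge
$e_0$, then it is discrete and faithful on $G$.
\end{lem}

\begin{proof}
If $e'$ follows $e$ without backtracking, then $D(e')\subset D(e)$ by (2) and
(3). Choose two edges that follow $e_0$ and two that follow $\bar e_0$. Let
$\delta>0$ be the least of the measures of their four sets, of $D(e_0)$, and of
$D(\bar e_0)$. We claim that
\[
|D(e)\mathbin\triangle D(e_0)|\ge\delta\qquad\text{for all }e\ne e_0 .
\]

This is clear for $e=\bar e_0$. Reversing both edges does not change the
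symmetric difference, so we may assume that $e$ lies beyond the terminal vertex
of $e_0$. Let $e'$ be the edge following $e_0$ in the direction of $e$.
If $e$ points away from $e_0$, then $D(e)\subset D(e')$. So $D(e_0)\sm D(e)$
contains the set of a chosen edge other than $e'$. If $e$ points toward $e_0$,
then $D(\bar e)\subset D(e_0)$. So $D(e)\sm D(e_0)$ contains $D(\bar e_0)$.
This proves the claim.

The function $A\mapsto|AD(e_0)\mathbin\triangle D(e_0)|$ is continuous on
$\psl$. Hence the preimage under $\hat\rho$ of a small neighborhood of the
identity lies in the stabilizer of $e_0$. The lemma follows.
\end{proof}

\subsection{The glued group}

Remove an open tubular neighborhood of $a\times\{1/2\}$ from $S\times[0,1]$.
The fundamental group of the resulting manifold is
\[
G=\langle\,\pi_1(S),\,m_1,\dots,m_k\mid[m_i,\alpha_i]=1\,\rangle,
\]
where $\pi_1(S)$ is carried by $S\times\{0\}$ and the $m_i$ are meridians.

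Let $\iota:\pi_1(S)\to G$ be induced by $S\times\{1\}$. A loop pushed from the
lower level to the upper one picks up a meridian at each crossing with $a$.
So, for suitable orientations of the $m_i$,
\begin{equation}\label{iota}
\iota(h)=m(c_1)\cdots m(c_r)\,h,
\end{equation}
with the $c_j$ as in \eqref{twist} and
$m(u\alpha_i^{\pm1}u^{-1})=um_i^{\pm1}u^{-1}$.

Cutting along the level $1/2$ splits $G$ as a graph of groups. It has a lower
vertex with group $\pi_1(S)$, an upper vertex with group $\iota(\pi_1(S))$, and
one edge for each component $W$ of $S\sm a$, with group $\pi_1(W)$.

\begin{thm}\label{glue}
Suppose that $[\rho],[\rho^t]\in\D$, and that all components of $a$ are upper
cusps of $\rho$ and lower cusps of $\rho^t$. Then the representation
$\hat\rho:G\to\psl$ given by
\[
\hat\rho|_{\pi_1(S)}=\rho,\qquad\hat\rho(m_i)=\rho(\alpha_i)^{t_i}
\]
is discrete and faithful.
\end{thm}

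\begin{proof}
By \eqref{twist} and \eqref{iota}, $\hat\rho\circ\iota=\rho^t$. Consider the
Bass--Serre tree of the splitting. Its vertices have infinite valence.
The stabilizer of an edge is conjugate to some $\pi_1(W)$, and $\hat\rho$ is
discrete and faithful on it, with parabolic boundary.

Let $e$ be an edge oriented from a lower vertex to an upper one. Define $D(e)$
and $D(\bar e)$ to be the upper and lower parts of the region of discontinuity
of $\hat\rho(\mathrm{Stab}\,e)$. This assignment is equivariant. The edges at a
vertex correspond to the regions in the universal cover of $S$. So condition
(3) of Lemma~\ref{pingpong} follows from Lemma~\ref{disjoint}, applied to
$\rho$ at the lower vertices and to $\rho^t$ at the upper vertices.

We claim that $D(e)\neq\emptyset$. Otherwise all upper ends of $N_W$ are
degenerate. Choose one whose subsurface $Z$ has a component $\alpha_i$ of $a$
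in its boundary. The manifold $N_W$ also covers $N_{\rho^t}$. By the covering
theorem, the chosen end covers a degenerate end $E$ of $N_{\rho^t}$.
The subsurface of $E$ has fundamental group commensurable with $\pi_1(Z)$, so
it is $Z$, and the two ends have the same ending lamination.

If $E$ were a lower end, then by Lemma~\ref{disjoint} this lamination would
also belong to a lower end of $N_W$, which is impossible. So $E$ is an upper
end. But then $\alpha_i$ is an upper cusp of $\rho^t$, contrary to the
hypothesis. This proves the claim.

By symmetry $D(\bar e)\ne\emptyset$. The two sets are open and disjoint, and
their union has full measure. Thus condition (2) holds, and
Lemma~\ref{pingpong} applies.
\end{proof}

We now fill the new cusps, as in the construction of Anderson and Canary.
Write $\tau_a$ for the product of the Dehn twists about the components of $a$.

\begin{cor}\label{fill}
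In the situation of Theorem~\ref{glue} there are discrete faithful
representations $\sigma_n$ of $\pi_1(S)$, defined for all $n\in\Z$ with $|n|$
large, such that
\[
\sigma_n\to\rho,\qquad \sigma_n(\alpha_i)^n\to\rho(\alpha_i)^{t_i}
\qquad(|n|\to\infty).
\]
They have the following further properties.
\begin{enumerate}
\item If $\rho^t$ has upper conformal boundary $Y\in\T$, then so does
$\tau_a^n\cdot\sigma_n$.
\item If the lower end of $\rho$ and the upper end of $\rho^t$ have ending
laminations that fill $S$, then $\sigma_n$ is doubly degenerate.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\hat N$ be the quotient manifold of $\hat\rho(G)$. The subgroups
$\langle\alpha_i,m_i\rangle\cong\Z^2$ are maximal abelian in $G$ and pairwise
non-conjugate. So they are the groups of distinct rank-two cusps of $\hat N$.
Fill these along the slopes $m_i\alpha_i^{-n}$. The subgroup $\pi_1(S)$ maps
isomorphically onto the quotient of $G$ by these slopes.

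The filling theorem gives holonomies $\phi_n:G\to\psl$ converging to
$\hat\rho$. Put $\sigma_n=\phi_n|_{\pi_1(S)}$. Then $\sigma_n$ is discrete and
faithful, and $\sigma_n(\alpha_i)^n=\phi_n(m_i)$, which gives the stated limits.
By \eqref{iota}, we also have $\phi_n\circ\iota=\tau_a^n\cdot\sigma_n$.

(1) Let $v$ be the vertex with stabilizer $\iota(\pi_1(S))$, and let
$\Delta=\Omega^+(\rho^t)$. By Lemma~\ref{disjoint}, $\Delta$ is disjoint from
$D(e)$ for every edge $e$ that starts at $v$. Suppose that $hv\ne v$, and let
$e$ be the first edge from $v$ toward $hv$. The nesting of the sets $D$ shows
that $\hat\rho(h)\Delta\subset D(e)$ up to measure zero. So the open sets
$\Delta$ and $\hat\rho(h)\Delta$ are disjoint.

It follows that $\Delta$ is a component of the region of discontinuity of
$\hat\rho(G)$, with stabilizer $\rho^t(\pi_1(S))$. Hence $Y$, marked by $\iota$,
is a component of the conformal boundary of $\hat N$. Filling preserves it.

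(2) The filled manifolds are homeomorphic to $S\times\R$. So $\hat N$ has
exactly two ends apart from the new cusps, each with cross-section $S$.
By the covering theorem, each of the two given degenerate ends covers one of
these ends. The degree is one, since the genera agree. The two images are
distinct, because the two vertex groups are not conjugate in $G$. Thus both
ends of $\hat N$ are degenerate, and filling preserves their ending laminations.
\end{proof}

\section{The condition for an exotic limit}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $\rho_n\to\rho$ is exotic about $\alpha$. Take $p$, $s_n$
and $\omega$ from Lemma~\ref{powers}. Lemma~\ref{prog} applies with $k_n=s_n$
and $q=1$. So every $\rho^{j\omega}$ is discrete and faithful, and $\alpha$ is
an upper cusp of it exactly when $p+j\ge0$.

If $p\ge1$, put $t=-p\omega$. Then $\alpha$ is an upper cusp of $\rho^t$ and a
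lower cusp of $\rho^{2t}$. If $p\le-2$, put $t=-(p+1)\omega$. Then $\alpha$ is
a lower cusp of $\rho^t$. It is an upper cusp of $\rho^{2t}$, because
$p-2(p+1)\ge0$.

Conversely, suppose that $t$ satisfies (1) and (2). Let $j\in\{1,2\}$ be the
index for which $\alpha$ is an upper cusp of $\rho^{jt}$. Apply
Corollary~\ref{fill} to $\rho^{jt}$ and its twist $\rho^{(3-j)t}$. We obtain
$\sigma_n\to\rho^{jt}$ and $k_n=\pm n$ with
$\sigma_n(\alpha)^{k_n}\to\rho(\alpha)^t$. By Lemma~\ref{remark},
$\tau^{-jk_n}\cdot\sigma_n\to\rho$. By density, we can choose quasi-Fuchsian
representations $\rho_n$ so close to $\tau^{-jk_n}\cdot\sigma_n$ that
\[
\rho_n\to\rho,\qquad\rho_n(\alpha)^{k_n}\to\rho(\alpha)^t .
\]

Take $p$ and $q$ from Lemma~\ref{prog}. If $j=1$, then $p+q\ge0>p+2q$, and
hence $p\ge-q\ge1$. If $j=2$, then $p+q<0\le p+2q$, and hence
$p\le-q-1\le-2$. In both cases $p\ne0,-1$, so the subsequence given by
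Lemma~\ref{prog} is exotic about $\alpha$. In both cases $p\geq0$ if and only
if $p+q\geq0$, which is the last assertion of the theorem.
\end{proof}

\section{Hausdorff limits of Bers slices}

Fix $Y\in\T$ and a simple closed curve $\alpha$, with Dehn twist $\tau$.
Consider the pairs $(\sigma,t)$ such that $[\sigma]\in\B_Y$, $\sigma(\alpha)$
is parabolic, and $[\sigma^t]\in\D$ has $\alpha$ as an upper cusp. Let
$\LL^+$ be the set of all the points $[\sigma^t]$, and $\LL^-$ the set of all
the points $[\sigma^{-t}]$. The next theorem is the higher genus counterpart of
\cite[Theorem 6.1(2)]{It} for this sequence of slices.

\begin{thm}\label{hausdorff}
As $n\to\infty$, the slices $\B_{\tau^nY}$ converge to $\LL^+\sqcup\LL^-$ in
the Hausdorff topology on closed subsets of $\D$. The curve $\alpha$ is an
upper cusp at every point of $\LL^+$ and a lower cusp at every point of
$\LL^-$.
\end{thm}

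\begin{proof}
Note that $\B_{\tau^nY}=\tau^n\cdot\B_Y$. We begin with an observation.
Suppose that $[\psi_n]\in\B_Y$, $\psi_n\to\sigma$, $|k_n|\to\infty$ and
$\psi_n(\alpha)^{k_n}\to\sigma(\alpha)^t$. After a small perturbation we may
assume that $[\psi_n]=Q(X_n,Y)$. In Lemma~\ref{prog} we then have $p=-1$, since
$y_n$ is constant. Hence $\alpha$ is an upper cusp of exactly one of $\sigma^t$
and $\sigma^{-t}$.

Suppose that $\tau^{k_n}\cdot[\psi_n]\to[\rho]$, where $[\psi_n]\in\B_Y$ and
$k_n\to\infty$. Pass to a subsequence so that $\psi_n\to\sigma$, with
$[\sigma]\in\B_Y$. By Lemma~\ref{remark}, $[\rho]=[\sigma^t]$ for some $t$ with
$\psi_n(\alpha)^{k_n}\to\sigma(\alpha)^t$. By the observation,
$[\rho]\in\LL^+\cup\LL^-$.

Conversely, let $(\sigma,t)$ be a pair as above. Then $\alpha$ is a lower cusp
of $\sigma$, because $\sigma$ has no upper cusps. Apply Corollary~\ref{fill} to
$\sigma^t$ and its twist $\sigma$, and put $\psi_n=\tau^n\cdot\sigma_n$.
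By part (1) of the corollary and density, $[\psi_n]\in\B_Y$. Moreover
\[
\psi_n\to\sigma,\qquad\psi_n(\alpha)^n\to\sigma(\alpha)^{-t}
\qquad(|n|\to\infty).
\]
So as $n\to+\infty$, the points $\tau^n\cdot[\psi_{-n}]$ and
$\tau^n\cdot[\psi_n]$ of $\B_{\tau^nY}$ converge to $[\sigma^t]$ and
$[\sigma^{-t}]$ respectively. By the observation, $\alpha$ is a lower cusp of
$\sigma^{-t}$.
\end{proof}

\section{Self-bumping of $\D$}

We say that $\D$ \emph{self-bumps} at a boundary point $[\rho]$ if
$V\cap\QF$ is disconnected for every sufficiently small neighborhood $V$ of
$[\rho]$. The results of this section connect this notion with
Theorem~\ref{main}. They are close to known results: see \cite{Mc,BH} for
Theorem~\ref{bump}(1), and \cite{Oh2} for the other statements. We give proofs
in the generality we need.

\begin{lem}\label{bounded}
Suppose that the lower conformal boundary of $\rho$ is a closed surface. If
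$Q(X_n,Y_n)\to[\rho]$ and $X_n$ leaves every compact subset of $\T$, then a
subsequence is exotic about some curve.
\end{lem}

\begin{proof}
Pass to a subsequence as in Theorem~\ref{BBCL}, such that shortest pants
decompositions of the $X_n$ converge to a lamination $\ell$ in the Hausdorff
topology. No minimal component of $\ell$ fills $S$, by Theorem~\ref{BBCL}(3).

We claim that, along a further subsequence, $m_\alpha(X_n)\to\infty$ for some
curve $\alpha$. If $\ell$ has a minimal component that is not a closed curve,
take for $\alpha$ a boundary curve of the subsurface it fills. If $\ell$ has a
non-isolated closed leaf, take that leaf. Otherwise the pants decompositions
are eventually constant. Then one of their curves has length tending to zero or
unbounded twisting, and we take that curve.

If $m_\alpha(Y_n)$ had a bounded subsequence, then $\alpha$ would be a lower
cusp of $\rho$. So $m_\alpha(Y_n)\to\infty$ as well. By Theorem~\ref{BBCL}(1),
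both $n_\alpha(X_n)$ and $n_\alpha(Y_n)$ are bounded. Hence both twisting
numbers tend to infinity in absolute value.
\end{proof}

\begin{thm}\label{bump}
\begin{enumerate}
\item $\D$ self-bumps at every exotic limit.
\item Let $[\rho]\in\D\sm\QF$. Suppose that its lower conformal boundary is a
closed surface, and that every component of its upper conformal boundary is a
thrice-punctured sphere. Then $\D$ self-bumps at $[\rho]$ if and only if
$[\rho]$ satisfies the condition of Theorem~\ref{main} for some curve.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $[\rho]$ be an exotic limit about $\alpha$. Define
\[
f(Q(X,Y))=\min\{|\tw_\alpha(X)|,\ |\tw_\alpha(Y)|\}.
\]
Locally $f$ varies by at most a universal constant $C_0$, and it tends to
infinity along the exotic sequence.

By density there is also a quasi-Fuchsian sequence $\rho_n$ that converges
strongly to $\rho$. We claim that $f$ is bounded along it. Otherwise
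Lemma~\ref{powers} gives, along a subsequence, convergent powers
$\rho_n(\alpha)^{s_n}$ with $|s_n|\to\infty$. By strong convergence their limit
is $\rho(h)$ for some $h$. Then $\rho_n(\alpha^{s_n}h^{-1})\to1$, which forces
$\alpha^{s_n}=h$ for all large $n$ \cite[Lemma 3.6]{JM}. This is absurd.

Suppose that $\D$ does not self-bump at $[\rho]$. Then there are arbitrarily
small neighborhoods $V$ of $[\rho]$ with $V\cap\QF$ connected. Each contains
tails of both sequences. So for every large $R$, each such $V$ contains a
quasi-Fuchsian point with $|f-R|\le C_0$. Choose $V$ depending on $R$, shrinking
to $[\rho]$, and so small that the complex length $\lambda$ of $\alpha$
satisfies $|\lambda|<R^{-2}$ on $V\cap\QF$.

As $R\to\infty$ we obtain a sequence that is exotic about $\alpha$. By
Lemma~\ref{powers}, along a subsequence,
\[
2\pi R^2<|2\pi i/\lambda|\le f+O(1)\le R+O(1).
\]
This is a contradiction.

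(2) By (1) and Theorem~\ref{main}, it remains to show that there is no
self-bumping when $[\rho]$ is not an exotic limit. Let $X$ be the lower
conformal boundary of $\rho$. By Lemma~\ref{bounded} and \eqref{conf}, every
sequence $Q(X_n,Y_n)\to[\rho]$ has $X_n\to X$.

Let $U$ be a neighborhood of $[\rho]$. By \cite[Theorem 1.5]{BBCM}, the Bers
slice $B=\{Q(X,Y)\mid Y\in\T\}$ does not self-bump at $[\rho]$. So the points of
$B$ near $[\rho]$ lie in a single component $C$ of $U\cap\QF$. Suppose that
$Q(X',Y')$ is close enough to $[\rho]$. Moving $X'$ to $X$ along a
Teichm\"uller geodesic gives a path in $U\cap\QF$ that ends at such a point of
$B$. Thus $V\cap\QF\subset C$ for some neighborhood $V\subset U$ of $[\rho]$.
Then $V\cup C\subset U$ is a neighborhood of $[\rho]$ whose intersection with
$\QF$ is the connected set $C$.
\end{proof}

\section{Maskit slices and limits of fiber groups}\label{sec:maskit}

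\subsection{Plumbing coordinates}

Let $a=\alpha_1\cup\dots\cup\alpha_d$ be a pants decomposition of $S$. Note
that $d\geq3$. Thrice-punctured sphere groups are rigid. So the discrete
faithful representations with $a$ parabolic all lie in a single family of
complex twists $\rho_z=\rho_0^z$, $z\in\C^d$. Up to an affine change, these are
Kra's plumbing coordinates \cite{Kr}. Let $\M^+$ (resp.\ $\M^-$) be the set of
$z$ for which $[\rho_z]\in\D$ and all the $\alpha_j$ are upper (resp.\ lower)
cusps.

Let $S_j$ be the component of $S\sm\bigcup_{i\ne j}\alpha_i$ that contains
$\alpha_j$. It is a one-holed torus or a four-holed sphere. Up to conjugacy, the
restriction of $\rho_z$ to $\pi_1(S_j)$ depends only on $z_j$. Let
$\M_j^\pm\subset\C$ be the sets of $z_j$ for which this restriction is discrete
and faithful, with $\alpha_j$ an upper or a lower cusp. These are the classical
Maskit slices. They are disjoint, closed and connected, and each is the closure
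of its interior.

A cusp that lies above (or below) a level surface still does so in the cover
associated to $S_j$. Hence
\begin{equation}\label{sides}
\M^\pm=\{z\mid[\rho_z]\in\D\text{ and }z_j\in\M_j^\pm\text{ for all }j\}.
\end{equation}
In particular $\M^\pm$ is closed. Its interior consists of the geometrically
finite groups with no further cusps, and it is dense in $\M^\pm$.

We change the signs of the coordinates if necessary. The standard plumbing
construction, which applies Maskit's combination theorems to small horodiscs at
the cusps \cite[Chapter VII]{Mas}, \cite{Kr}, then gives the following facts.
\begin{description}
\item[(P1)] There is $c>0$ such that $\{\pm\im z_j>c\}\subset\M_j^\pm$, and
such that $z\in\M^\pm$ whenever $\pm\im z_j>c$ for all $j$.
\item[(P2)] If $z_1$ lies in the interior of $\M_1^-$, then $z\in\M^-$ whenever
$\im z_2,\dots,\im z_d$ are sufficiently negative.
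\end{description}

\subsection{Limits of fiber groups}

Let $\mathcal F\subset\D$ be the closure of the set of fiber groups. Doubly
degenerate groups depend continuously on their pairs of ending laminations
\cite[Section 6]{LS}. The pairs of invariant laminations of pseudo-Anosov maps
are dense among these pairs. So $\mathcal F$ contains all doubly degenerate
groups.

\begin{lem}\label{fiber}
If $\mu\in\partial\M^+$ and $\nu\in\partial\M^-$, then $[\rho_z]\in\mathcal F$
for
\[
z=(2\mu_1-\nu_1,\ \mu_2,\ \dots,\ \mu_d).
\]
\end{lem}

\begin{proof}
We first use a Baire category argument, as in \cite{CH}. The parameters with an
additional parabolic lie in countably many complex hypersurfaces. Every
neighborhood of a point of $\partial\M^+$ meets both the interior and the
complement of $\M^+$, so $\partial\M^+$ separates it. A complex hypersurface
cannot separate a ball. Hence each hypersurface meets $\partial\M^+$ in a
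nowhere dense subset of $\partial\M^+$.

Thus the points with no additional parabolic are dense in $\partial\M^+$. Such
a point is not geometrically finite, so its lower end has an ending lamination
that fills $S$. The same holds for $\partial\M^-$ and the upper end. Since
$\mathcal F$ is closed, we may assume that $\mu$ and $\nu$ are points of this
kind.

Apply Corollary~\ref{fill} to $\rho_\mu$ and $t=\nu-\mu$. It gives doubly
degenerate representations $\sigma_n\to\rho_\mu$ with
$\sigma_n(\alpha_1)^n\to\rho_\mu(\alpha_1)^{\nu_1-\mu_1}$. Let $\tau_1$ be the
Dehn twist about $\alpha_1$. The representations $\tau_1^{-n}\cdot\sigma_n$ are
doubly degenerate, and by Lemma~\ref{remark} they converge to a conjugate of
$\rho_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maskit}]
Conditions (1) and (2) are equivalent by Theorems~\ref{main} and \ref{bump}.

(2)$\Rightarrow$(4). The curve in Theorem~\ref{main} is parabolic for $\rho_z$,
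so it is one of the $\alpha_j$, and it is an upper cusp of $\rho_z$. Let $t$ be
given by that theorem, and let $\mu$ be obtained from $z$ by adding $t$ to the
$j$-th coordinate. Then $[\rho_\mu]\in\D$ and $\alpha_j$ is an upper cusp of
$\rho_\mu$. By \eqref{sides}, $\mu\in\M^+$. The twist by $2t$ has $\alpha_j$ as
a lower cusp, so $2\mu_j-z_j=z_j+2t\in\M_j^-$.

(4)$\Rightarrow$(3). We may assume that $j=1$. Write $z=(z_1,z')$, and consider
the connected set
\[
Z=\{w\in\C\mid 2w-z_1\in\M_1^-\}.
\]
By (4), it contains a point $w$ with $(w,z')\in\M^+$. By (P1), it also contains
points $w\in\M_1^-$, and for these $(w,z')\notin\M^+$. So there is $w\in Z$
with $(w,z')\in\partial\M^+$.

Let $\nu_1$ be an interior point of $\M_1^-$. By (P2), it is the first
coordinate of a point of $\M^-$. Increase the imaginary part of the second
coordinate of this point, keeping the others fixed. By (P1) and \eqref{sides}
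we eventually leave $\M^-$, so we pass through a point $\nu\in\partial\M^-$
with first coordinate $\nu_1$. By Lemma~\ref{fiber}, the group with parameter
$(2w-\nu_1,z')$ lies in $\mathcal F$. Now let $\nu_1$ tend to
$2w-z_1\in\M_1^-$. We obtain $[\rho_z]\in\mathcal F$.

(3)$\Rightarrow$(2). A fiber group has no conformal boundary. So by
\eqref{conf}, in any quasi-Fuchsian sequence converging to it, the lower
conformal boundaries leave every compact subset of $\T$. By density and a
diagonal argument, $[\rho_z]$ is the limit of a sequence $Q(X_n,Y_n)$ in which
$X_n$ leaves every compact set. Lemma~\ref{bounded} gives (2).

Finally, suppose that $\im z_j>c$ for all $j$ and that $\im z_1>3c$. Choose
$\mu_1$ with
\[
c<\im\mu_1<\tfrac12(\im z_1-c).
\]
By (P1), $(\mu_1,z')\in\M^+$ and $2\mu_1-z_1\in\M_1^-$. So (4) holds.
\end{proof}

\begin{thebibliography}{BBCM}

\bibitem[AC]{AC} J.~W.~Anderson and R.~D.~Canary.
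{\it Algebraic limits of Kleinian groups which rearrange the pages of a book.}
Invent. Math. {\bf 126} (1996), 205--214.

\bibitem[Bo]{Bo} F.~Bonahon.
{\it Bouts des vari\'et\'es hyperboliques de dimension $3$.}
Ann. of Math. {\bf 124} (1986), 71--158.

\bibitem[BB]{BB} J.~Brock and K.~Bromberg.
{\it On the density of geometrically finite Kleinian groups.}
Acta Math. {\bf 192} (2004), 33--93.

\bibitem[BBCL]{BBCL} J.~Brock, K.~Bromberg, R.~Canary and C.~Lecuire.
{\it Convergence and divergence of Kleinian surface groups.}
J. Topol. {\bf 8} (2015); arXiv:1407.4439.

\bibitem[BBCM]{BBCM} J.~Brock, K.~Bromberg, R.~Canary and Y.~Minsky.
{\it Local topology in deformation spaces of hyperbolic $3$-manifolds.}
Geom. Topol. {\bf 15} (2011); arXiv:0911.1432.

\bibitem[BCM]{BCM} J.~Brock, R.~Canary and Y.~Minsky.
{\it The classification of Kleinian surface groups, II: The Ending Lamination
Conjecture.} Ann. of Math. {\bf 176} (2012), 1--149.

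\bibitem[Brom]{Brom} K.~Bromberg.
{\it The space of Kleinian punctured torus groups is not locally connected.}
Duke Math. J. {\bf 156} (2011); arXiv:0901.4306.

\bibitem[BH]{BH} K.~Bromberg and J.~Holt.
{\it Self-bumping of deformation spaces of hyperbolic $3$-manifolds.}
J. Differential Geom. {\bf 57} (2001), 47--65.

\bibitem[Ca1]{Ca1} R.~D.~Canary.
{\it Ends of hyperbolic $3$-manifolds.}
J. Amer. Math. Soc. {\bf 6} (1993), 1--35.

\bibitem[Ca2]{Ca2} R.~D.~Canary.
{\it A covering theorem for hyperbolic $3$-manifolds and its applications.}
Topology {\bf 35} (1996), 751--778.

\bibitem[CH]{CH} R.~D.~Canary and S.~Hersonsky.
{\it Ubiquity of geometric finiteness in boundaries of deformation spaces of
hyperbolic $3$-manifolds.} Amer. J. Math. {\bf 126} (2004).

\bibitem[EH]{EH} R.~Evans and J.~Holt.
{\it Non-wrapping of hyperbolic interval bundles.}
Geom. Funct. Anal. {\bf 18} (2008).

\bibitem[FPS]{FPS} D.~Futer, J.~Purcell and S.~Schleimer.
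{\it Effective drilling and filling of tame hyperbolic $3$-manifolds.}
Comment. Math. Helv. {\bf 97} (2022); arXiv:2104.09983.

\bibitem[It]{It} K.~Ito.
{\it Convergence and divergence of Kleinian punctured torus groups.}
Amer. J. Math. {\bf 134} (2012); arXiv:math/0701342.

\bibitem[JM]{JM} T.~J{\o}rgensen and A.~Marden.
{\it Algebraic and geometric convergence of Kleinian groups.}
Math. Scand. {\bf 66} (1990), 47--72.

\bibitem[KT]{KT} S.~P.~Kerckhoff and W.~P.~Thurston.
{\it Noncontinuity of the action of the modular group at Bers' boundary of
Teichm\"uller space.} Invent. Math. {\bf 100} (1990), 25--47.

\bibitem[Kr]{Kr} I.~Kra.
{\it Horocyclic coordinates for Riemann surfaces and moduli spaces, I.}
J. Amer. Math. Soc. {\bf 3} (1990), 499--578.

\bibitem[LS]{LS} C.~Leininger and S.~Schleimer.
{\it Connectivity of the space of ending laminations.}
Duke Math. J. {\bf 150} (2009); arXiv:0801.3058.

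\bibitem[Mas]{Mas} B.~Maskit.
{\it Kleinian groups.} Springer, 1988.

\bibitem[Mc]{Mc} C.~T.~McMullen.
{\it Complex earthquakes and Teichm\"uller theory.}
J. Amer. Math. Soc. {\bf 11} (1998), 283--320.

\bibitem[Mi]{Mi} Y.~N.~Minsky.
{\it The classification of Kleinian surface groups, I: Models and bounds.}
Ann. of Math. {\bf 171} (2010), 1--107.

\bibitem[NS]{NS} H.~Namazi and J.~Souto.
{\it Non-realizability and ending laminations: proof of the density
conjecture.} Acta Math. {\bf 209} (2012), 323--395.

\bibitem[Oh1]{Oh1} K.~Ohshika.
{\it Realising end invariants by limits of minimally parabolic, geometrically
finite groups.} Geom. Topol. {\bf 15} (2011); arXiv:math/0504546.

\bibitem[Oh2]{Oh2} K.~Ohshika.
{\it Divergence, exotic convergence and self-bumping in quasi-Fuchsian spaces.}
arXiv:1010.0070.

\end{thebibliography}
\end{document}
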